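\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\bM}{\mathbf M}
\newcommand{\bg}{\mathbf g}
\newcommand{\sfG}{\mathsf G}
\newcommand{\sfT}{\mathsf T}
\newcommand{\sfC}{\mathsf C}
\newcommand{\sfh}{\mathsf h}
\newcommand{\sR}{\mathscr R}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\epsilon}
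\newcommand{\Ups}{\Upsilon}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Diffb}{\mathrm{Diff}_{\mathrm b}}
\newcommand{\CIc}{C^\infty_{\mathrm c}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\pfstep}[1]{\smallskip\noindent$\bullet$\ \textit{#1}}

\begin{document}

\title[Instability of rotating black strings]{Gregory--Laflamme instability of rotating black strings in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that black strings built from rotating vacuum black holes have exponentially growing modes at all sufficiently long wavelengths. This establishes the Gubser--Mitra conjecture, in the sense of mode instability, for a general class of stationary asymptotically flat black holes of any dimension $d\geq 4$. The class contains every non-extremal Kerr and Myers--Perry black hole. The growth rate at wave number $k$ is $k/\sqrt{d-2}+o(k)$, whatever the mass and the angular momenta. Following H\"afner, Hintz and Vasy, we use constraint damping to make the gauge-fixed Einstein operator non-degenerate at zero energy. The low frequency spectrum is then governed by a linear pencil of matrices. Conservation laws at infinity locate an unstable root of the pencil, and a flux identity on the event horizon shows that the root is isolated. We need neither the mode stability of the black hole nor a classification of its stationary perturbations.
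\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

We study long wavelength perturbations of black strings by means of the low energy spectral theory of the linearized Einstein equation. Let $(M,g)$ be a stationary, asymptotically flat black hole of dimension $n+1\geq 4$ with $\Ric(g)=0$. The associated \emph{black string}
\[
  (\bM,\bg)=(M\times\R_z,\ g+dz^2)
\]
is again a vacuum spacetime. Gregory--Laflamme \cite{GL} discovered numerically that, when $g$ is a Schwarzschild metric, the linearized equation
\begin{equation}\label{EqLin}
  D_\bg\Ric(u)=0
\end{equation}
has solutions which grow exponentially in time. Gubser--Mitra \cite{GM} conjectured that a translation invariant black hole spacetime has such an instability exactly when it is locally thermodynamically unstable. For the strings considered here this is always the case \cite[\S4]{DFMRS}: by scaling, the mass is homogeneous of degree $\frac{n-2}{n-1}<1$ in the area and the angular momenta, so it is not a convex function of them. The conjecture thus predicts growing modes for all vacuum black strings, however the black hole rotates.

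We prove this prediction for the \emph{admissible} black holes of Definition~\ref{DefAdm}. In brief, these have a connected non-degenerate Killing horizon, a simply connected analytic exterior, and enough spatial symmetry to fix their position and orientation. As in the formulation of the conjecture in \cite{HW}, they belong to a family in which the area and the angular momenta vary independently.

\begin{thm}\label{ThmI}
Let $n\geq 3$. Let $(M,g)$ be a non-extremal $(n+1)$-dimensional Kerr or Myers--Perry black hole with arbitrary angular momenta, or more generally any admissible black hole. Then for every sufficiently small $k>0$, equation~\eqref{EqLin} has a solution
\begin{equation}\label{EqDisp}
  u=e^{\lambda(k)t+ikz}u_0,\qquad \lambda(k)=\frac{k}{\sqrt{n-1}}+o(k)\quad(k\to0),
\end{equation}
which is not pure gauge. The tensor $u_0$ is independent of $t$ and $z$, axisymmetric, smooth up to the future event horizon, and rapidly decaying at spatial infinity.
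\end{thm}

The full statement is Theorem~\ref{ThmMain}. It also gives the instability of $M\times Y$ for every sufficiently large rescaling $Y$ of a closed Ricci-flat manifold, and the instability of light massive spin~$2$ fields on $M$.

Three earlier results are closest to ours. Collingbourne \cite{Col} constructed growing modes of the five-dimensional Schwarzschild string for an explicit range of $k$ by reduction to an ODE, and listed the Kerr string among the open extensions. Hollands--Wald \cite{HW} proved the Gubser--Mitra conjecture in the sense of \emph{canonical energy}: a thermodynamically unstable brane has long wavelength perturbations of negative energy. This obstructs decay to a stationary state, but does not by itself give growth. Prabhu--Wald \cite{PW} showed that a perturbation of negative energy grows exponentially if it is the time derivative of another solution; see \cite[\S1.5]{Col} for the application to the Schwarzschild string. We know of no verification of this extra condition for general rotating branes, and the method yields neither a mode nor its frequency. Theorem~\ref{ThmI} provides both. In return, our symmetry and regularity hypotheses are stronger than those of \cite{HW}.

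\subsection{Ingredients of the proof}

The main idea comes from the proof by H\"afner--Hintz--Vasy \cite{HHV} of the linear stability of slowly rotating Kerr black holes. One replaces $D_\bg\Ric$ by a gauge-fixed wave operator $L$, whose spectral family satisfies Fredholm estimates uniformly down to zero frequency. \emph{Constraint damping} removes the generalized zero modes which violate the gauge condition \cite[\S\S9.3, 10]{HHV}. The spectrum near zero is then determined by finite-dimensional pairings between the kernel and the cokernel, provided these are non-degenerate \cite[\S11.1]{HHV}. In \cite{HHV}, this shows that the zero resonance does not move when the black hole starts to rotate. We use it to show that the zero resonance \emph{does} move when the wave number $k$ is switched on.

\subsubsection{Reduction to a matrix pencil}
Let $\cK$ and $\cC$ be the kernel and cokernel of $L$ at zero energy. The commutators $[L,t]$ and $[L,z]$ induce linear maps $Q_t,Q_z\colon\cK\to\cC$. We show that there is a mode with $\lambda=ck$ whenever a certain matrix
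\[
  cQ_t+iQ_z+o(1),\qquad k\to 0,
\]
is singular. It therefore suffices to find an isolated zero of $\det(cQ_t+iQ_z)$ in $\Re c>0$.

\subsubsection{The unstable root}
The leading coefficient at infinity of an element of $\cK$ defines an effective stress tensor $\sfT$, which obeys $\sfT^{zz}=-\frac1{n-1}\sfT^{tt}$. Because of constraint damping, solutions of $Lu=0$ which are linear in $(t,z)$ satisfy the gauge condition, and at infinity this condition says that $\sfT$ is conserved. These two facts force $c=(n-1)^{-1/2}$ to be a root. This makes rigorous the picture, due to Buchel \cite{Buc} and Emparan--Harmark--Niarchos--Obers \cite{EHNO}, of the instability as a sound wave with imaginary speed. For static branes, the slope in~\eqref{EqDisp} was derived formally in \cite{EHNO,CEH}.

\subsubsection{Non-degeneracy}
The root is isolated if $Q_t$ is invertible. The pairings in \cite{HHV} are computed from an explicit list of zero modes. No such list is available here, and additional zero modes are expected at large angular momenta \cite{DFMRS}. We argue instead that a kernel element of $Q_t$ gives a solution $th+\breve h$ of~\eqref{EqLin}, whose canonical energy flux through the horizon must vanish. The positivity of this flux, familiar from \cite{HW}, implies that $h$ does not change the geometry of the horizon. Unique continuation from the horizon then gives $h=0$.

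\subsection{Further related work}

Rotating black strings have been studied numerically, for example in \cite{DFMRS,DIMSW}. The relation with massive spin~$2$ fields was pointed out by Babichev--Fabbri \cite{BF}. See \cite{BCP,ES} for numerical results for such fields on Kerr spacetimes, and \cite{DS} for a recent separation of variables.

Constraint damping was introduced in numerical relativity, see \cite{GCHM}, and entered stability proofs with \cite{HV}. The results of \cite{HHV} have since been extended to all subextremal Kerr black holes \cite{AHW,HHV2,HinCD}, and to the nonlinear problem \cite{HinNL}. Our Fredholm theory is an elementary variant of that of Vasy \cite{Vas13,Vas21} and Warnick \cite{War}, and is based on the red-shift effect \cite{DR}. That a non-degenerate Killing horizon determines a vacuum metric to infinite order goes back to Moncrief \cite{Mon}; see also \cite{KP}. We use a linearized version of this, together with an analyticity theorem of Petersen--Vasy \cite{PV}.

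\subsection{Future directions}

Our results are linear, and they are not uniform in the extremal limit. We do not prove that $\lambda(k)$ is real or unique, and we do not follow it to the threshold wave number. The symmetry assumption~\eqref{EqGroup} excludes the zero modes which translate or tilt the black hole. Removing it would require a second order expansion at zero energy, as would treating a turning point of a family of black holes.

\subsection{Outline of the paper}
\begin{itemize}
\item In \S\ref{SM}, we define admissible black holes and check the definition for the Myers--Perry family.
\item In \S\ref{SF}, we prove uniform Fredholm estimates at low energies.
\item In \S\ref{SCD}, we construct the gauge-fixed Einstein operator with constraint damping.
\item In \S\ref{SZ}, we study its zero energy modes and find the unstable root.
\item In \S\ref{SN}, we prove that $Q_t$ is invertible.
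\item In \S\ref{SPf}, we construct the growing modes.
\end{itemize}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The spacetime manifold and the class of metrics}\label{SM}

\subsection{Admissible black holes}

Fix $n\geq 3$ and a compact group $\cG\subset O(n)$ such that
\begin{equation}\label{EqGroup}
\begin{gathered}
  \text{$\cG$ fixes no non-zero vector, and every antisymmetric matrix}\\
  \text{which commutes with $\cG$ lies in the Lie algebra of $\cG$.}
\end{gathered}
\end{equation}
Let $\Phi_1,\dots,\Phi_N$ be a basis of the space of these matrices. The main example is the group generated by $-I$ and a maximal torus of $SO(n)$.

Let $X$ be a connected and simply connected $n$-manifold with compact connected boundary $S$. Suppose that outside a compact set, $X$ equals $\{r=|x|>R_0\}\subset\R^n$, and that $\cG$ acts on $X$, linearly on this end. We regard the $\Phi_j$ as vector fields and extend $r$ to a positive invariant function on $X$. We fix a radial cutoff $\chi$ which is supported in the end and equals $1$ near infinity.

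We write $\cA^\alpha$ for the space of functions which are smooth up to $S$ and satisfy $|\pa_x^Iu|\leq C_Ir^{-\alpha-|I|}$ on the end, and we set $\cA^{\alpha-}=\bigcap_{\eps>0}\cA^{\alpha-\eps}$. For tensors, this refers to Cartesian components. The space $r^{-\alpha}\Diffb^m$ consists of the smooth differential operators which on the end equal $\sum_{|I|\leq m}a_I\pa_x^I$ with $a_I\in\cA^{\alpha-|I|}$. Put
\[
  M=\R_t\times X,\qquad T=\pa_t,\qquad \cH=\R_t\times S,\qquad \underline g=-dt^2+dx^2.
\]

\begin{definition}\label{DefAdm}
A Ricci-flat Lorentzian metric $g$ on $M$ which is invariant under $T$ and $\cG$ is an \emph{admissible black hole} if the following conditions hold.
\begin{enumerate}
\item[(A1)] We have $g-\underline g\in\cA^{n-2}$, and $g(T,T)\in-1+\mathfrak m\,r^{2-n}+\cA^{n-2+\eps}$ for some $\mathfrak m,\eps>0$.
\item[(A2)] The hypersurface $\cH$ is null, with generator $K=T+\sum\Omega_j\Phi_j$ for some $\Omega_j\in\R$. On $\cH$ we have $\nabla_KK=\kappa K$ with a constant $\kappa>0$, and $K$ is timelike just outside $\cH$.
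\item[(A3)] At each point of $M\setminus\cH$, some linear combination of $T,\Phi_1,\dots,\Phi_N$ is timelike.
\item[(A4)] In some real analytic atlas of $M$, the tensors $g,T,\Phi_j$ are analytic up to $\cH$.
\item[(A5)] There is a smooth family $g_b$, $b\in\R^{N+1}$ near $0$, of Ricci-flat metrics on $M$ which are invariant under $T$ and $\cG$ and have $\cH$ as a Killing horizon. It satisfies $g_0=g$ and $\pa_bg_b|_{b=0}\in\cA^{n-2}$. The area of $S$ and the Komar integrals $\int_S\star\,d\Phi_j^\flat$ are local coordinates on the parameter space at $b=0$.
\end{enumerate}
\end{definition}

\subsection{The Myers--Perry family}

Write $n=2N+\varepsilon$ with $\varepsilon\in\{0,1\}$. Use coordinates $(x_j,y_j)$, $1\leq j\leq N$, on $\R^n$, together with $x_0$ if $\varepsilon=1$. Given $\mathfrak m>0$ and $a\in\R^N$, define $\varrho>0$, $\mathsf P$ and $\mathsf F>0$ by
\[
  \sum_j\frac{x_j^2+y_j^2}{\varrho^2+a_j^2}+\varepsilon\frac{x_0^2}{\varrho^2}=1,\qquad
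  \mathsf P=\prod_j(\varrho^2+a_j^2),\qquad
  \mathsf F=1-\sum_j\frac{a_j^2(x_j^2+y_j^2)}{(\varrho^2+a_j^2)^2}.
\]
The Myers--Perry metric \cite{MP} in Kerr--Schild form is
\[
  g=\underline g+\frac{\mathfrak m\varrho^{2-\varepsilon}}{\mathsf P\mathsf F}\Bigl(dt+\sum_j\frac{\varrho(x_jdx_j+y_jdy_j)-a_j(x_jdy_j-y_jdx_j)}{\varrho^2+a_j^2}+\varepsilon\frac{x_0dx_0}{\varrho}\Bigr)^2.
\]
For $n=3$ this is the Kerr metric of mass $\mathfrak m/2$. It is \emph{non-extremal} if $\mathsf P-\mathfrak m\varrho^{2-\varepsilon}$ has a positive root and the largest one, $\varrho_+$, is simple. In this case $\{\varrho=\varrho_+\}$ is a Killing horizon with $\kappa>0$ and $\Omega_j=a_j/(\varrho_+^2+a_j^2)$. Its area and Komar integrals are fixed non-zero multiples of $\mathfrak m\varrho_+$ and $\mathfrak ma_j$; see \cite{MP}.

\begin{lemma}\label{LemmaMP}
Every non-extremal Myers--Perry black hole is admissible.
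\end{lemma}
\begin{proof}
Let $X=\{\varrho\geq\varrho_+\}$, which is the exterior of an ellipsoid. Let $\cG$ be generated by $-I$ and the rotations $\Phi_j=x_j\pa_{y_j}-y_j\pa_{x_j}$. Conditions (A1) and (A4) are clear from the formula for $g$. The vector $W=T+\sum_j\frac{a_j}{\varrho^2+a_j^2}\Phi_j$ satisfies
\[
  g(W,W)=-\mathsf F\,(1-\mathfrak m\varrho^{2-\varepsilon}/\mathsf P),
\]
which gives (A3). Since $K$ is orthogonal to the $\Phi_j$ on $\cH$, we have $g(K,K)=g(W,W)+O((\varrho-\varrho_+)^2)$, which gives the last part of (A2).

For (A5), we vary $(\mathfrak m,a)$ and identify the exteriors by equivariant diffeomorphisms which equal the identity for large $r$. If all $\mathfrak ma_j$ are held fixed, then $\mathsf P/\mathfrak m-\varrho^{2-\varepsilon}$ has negative $\mathfrak m$-derivative. Its $\varrho$-derivative at $\varrho_+$ is positive. Hence $\pa_{\mathfrak m}(\mathfrak m\varrho_+)>0$.
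\end{proof}

\subsection{The black string; function spaces}\label{SsString}

From now on $(M,g)$ is admissible, and geometric operators refer to $\bg$. We write $Z=\pa_z$, and we denote $\cH\times\R_z$ by $\cH$ as well. A tensor on $\bM$ is \emph{invariant} if it is preserved by $T$, $Z$ and $\cG$. Such tensors are the $\cG$-invariant sections of a vector bundle over $X$. \emph{All function spaces on $X$ below consist of invariant sections.}

On a cross section of the horizon of $M$, define the rotation 1-form $\varpi$ by $\nabla_VK=\varpi(V)K$. Moving the section by an amount $\varphi$ along $K$ changes $\varpi$ by $\kappa\,d\varphi$. We may thus choose the section so that
\begin{equation}\label{EqDivFree}
  \dv\varpi=0.
\end{equation}
Since $\varphi$ is unique up to a constant, this section is $\cG$-invariant. It is analytic, being locally the graph, over an analytic section, of a solution of a Poisson equation with analytic coefficients. In the associated Gaussian null coordinates \cite{MI}, which are analytic, we have $K=\pa_v$, $\cH=\{\rho=0\}$, $\rho\geq0$, and
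\begin{equation}\label{EqGN}
  \bg=2\,dv\,d\rho-f\,dv^2+\gamma_{AB}(dy^A+U^Adv)(dy^B+U^Bdv),\qquad f|_{\rho=0}=0.
\end{equation}
Here $y\in S\times\R_z$, the group $\cG$ acts on $y$ only, and $t-v$ is an invariant function. Moreover
\[
  f=2\kappa\rho+O(\rho^2),\qquad U=O(\rho).
\]
The components of an invariant tensor are independent of $v$ and $z$. By analyticity, $\bg$ and its symmetries extend to $\rho>-\eps$ for some $\eps>0$.

For $s\in\mathbb N_0$ and $\alpha\in\R$, let $H^{s,\alpha}$ be the weighted Sobolev space whose norm $\|\cdot\|_{s,\alpha}$ is the $H^s$ norm on the compact part of $X$, and whose squared norm on the end is
\[
  \sum_{|I|\leq s}\int|r^{\alpha+|I|}\pa_x^Iu|^2\,r^{-n}\,dx.
\]
Thus $H^{\infty,\alpha}\subset\cA^\alpha\subset H^{\infty,\alpha-\eps}$. We use the following facts about the Laplacian $\Delta=\sum\pa_j^2$ on $\R^n$; see \cite{McO} and \cite[\S1]{Bar}.
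\begin{enumerate}
\item[(L1)] The map $\Delta\colon H^{s+1,\alpha}(\R^n)\to H^{s-1,\alpha+2}(\R^n)$ is invertible for $0<\alpha<n-2$. For $-1<\alpha<0$ it is onto, and its kernel consists of the constants.
\item[(L2)] The Newton potential of a function in $\cA^{n+1-}$ lies in $\C r^{2-n}+\cA^{n-1-}$ near infinity.
\end{enumerate}

Every vector field $V$ satisfies an identity of the schematic form
\begin{equation}\label{EqProl}
  \nabla^2V=\mathrm{Riem}*V+\nabla(\cL_V\bg).
\end{equation}
Along any curve, this is a linear ODE for $(V,\nabla V)$ whose source is determined by $\cL_V\bg$. In particular, a Killing vector field is determined by its 1-jet at one point.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Uniform Fredholm theory at low energies}\label{SF}

Let $\Box=-\tr\nabla^2$, acting on 1-forms or symmetric 2-tensors. For an operator $P$ on $\bM$ which commutes with the symmetries, we consider the spectral family
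\[
  \widehat P(\lambda,k)=e^{-\lambda t-ikz}Pe^{\lambda t+ikz}
\]
on invariant sections, and we write $\widehat P(0)=\widehat P(0,0)$. We only need frequencies $\lambda=ck$ with
\[
  c\in\mathbb D:=\{|c-c_0|\leq c_0/2\},\qquad c_0:=(n-1)^{-1/2}.
\]
Note that $\Re(1+c^2)\geq 1$ on $\mathbb D$.

We may add to $\widehat\Box(0)$ any operator of the form $\sum A_j\cL_{\Phi_j}$ without changing its action on invariant sections. By (A3), its principal symbol is positive, away from $S$, on the non-zero covectors which annihilate all $\Phi_j$. Locally, it therefore becomes positive definite upon subtracting a large multiple of $\sum\cL_{\Phi_j}^2$. Using an invariant partition of unity, we can thus regard $\widehat\Box(0)$ as an operator whose scalar principal symbol $p$ is positive definite on $X\setminus S$ and unchanged for large $r$. Near $S$ we can take, by~\eqref{EqGN},
\begin{equation}\label{EqSymb}
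  p=f\xi^2-2\xi\,U^A\eta_A+\gamma^{AB}\eta_A\eta_B\gtrsim\rho\xi^2+|\eta|^2.
\end{equation}

A \emph{smoothing term} is a finite sum of operators $\langle\cdot,e'\rangle e$ with $e\in\CIc(X)$ and $e'\in\CIc(X\setminus S)$. Elements of $\CIc(X)$ need not vanish at $S$.

\begin{definition}
A $\cG$-equivariant family $P(k)=P_0+kP_1+k^2P_2$ is \emph{of wave type} if each $P_j$ is a differential operator of order $2-j$ plus a smoothing term, if $P_0$ has principal symbol $p$, and if for large $r$
\[
  P_0+\Delta\in r^{-3}\Diffb^2,\qquad P_1\in r^{-2}\Diffb^1,\qquad P_2-\zeta\in\cA^1,
\]
where $\zeta\in\C$ and $\Re\zeta\geq 1$.
\end{definition}

By (A1), the family $\widehat\Box(ck,k)$ is of wave type with $\zeta=1+c^2$. For $k\geq0$, let $\cX_k^{s,\alpha}\subset H^{s,\alpha}$ be the completion of $\CIc(X)$ in the norm
\[
  \bigl(\|u\|_{s,\alpha}^2+\|\widehat\Box(0)u\|_{s-1,\alpha+2}^2+k^4\|u\|_{s-1,\alpha+2}^2\bigr)^{1/2}.
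\]
Every family of wave type maps this space boundedly to $H^{s-1,\alpha+2}$. Note that $H^{s+1,\alpha}\subset\cX_0^{s,\alpha}$.

\begin{prop}\label{PropF}
Let $P(k)$ be of wave type, with polynomial dependence on additional parameters in a compact set. There is $s_0$ such that for all integers $s\geq s_0$ and all $\alpha\in(0,n-2)$, the following statements hold for small $k\geq0$, uniformly in the parameters.
\begin{enumerate}
\item The operator $P(k)\colon\cX_k^{s,\alpha}\to H^{s-1,\alpha+2}$ is Fredholm of index $0$. With $C,R$ independent of $k$,
\begin{equation}\label{EqEst}
  \|u\|_{\cX_k^{s,\alpha}}\leq C\bigl(\|P(k)u\|_{s-1,\alpha+2}+\|u\|_{L^2(r\leq R)}\bigr).
\end{equation}
\item If $u\in\cX_0^{s,\alpha}$ and $P_0u\in H^{s'-1,\alpha'+2}$, where $s'\geq s$ and $\alpha\leq\alpha'<n-2$, then $u\in\cX_0^{s',\alpha'}$.
\item Elements of $\ker P(k)$ are smooth up to $S$. For $k>0$ they are Schwartz at infinity. For $k=0$ they lie in $r^{2-n}\sfC+\cA^{n-1-}$ near infinity, for some constant tensor $\sfC$.
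\end{enumerate}
\end{prop}

\begin{proof}
In proving~\eqref{EqEst}, we may take $u\in\CIc(X)$ and drop the smoothing terms. Write $P=P(k)$.

\pfstep{Estimate near the horizon.} Let $u$ be supported in a collar on which~\eqref{EqSymb} holds. We use a density, a Hermitian fiber metric and a metric connection which are independent of $\rho$. Let $\cN$ be the sum of $\|\rho^{1/2}\pa_\rho^su\|$ and of the $L^2$ norms of those derivatives of $u$ of order $s$ which involve at least one $y$-derivative.

Let $w$ be a derivative of $u$ of order $s-1$, cut off to a chart of $S$. Then $\|Pw\|\lesssim\|Pu\|_{H^{s-1}}+\|u\|_{H^s}$. Integrating by parts in $\Re\langle Pw,w\rangle$ gives no boundary term, since $f$ and $U$ vanish at $\rho=0$. By~\eqref{EqSymb},
\begin{equation}\label{EqTan}
  \cN^2\lesssim\bigl(\|Pu\|_{H^{s-1}}+\|u\|_{H^s}\bigr)\|u\|_{H^{s-1}}.
\end{equation}
Now let $w=\pa_\rho^{s-1}u$, and let $a$ be the matrix coefficient of $\pa_\rho$ in $-P$. Up to terms whose norm is $\lesssim\cN+\|u\|_{H^{s-1}}$,
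\[
  -\pa_\rho^{s-1}Pu=\bigl(f\pa_\rho^2-2U^A\nabla_A\pa_\rho+\gamma^{AB}\nabla_A\nabla_B\bigr)w+\bigl((s-1)\pa_\rho f+a\bigr)\pa_\rho w.
\]
Pair this with $\pa_\rho w$ and take real parts. The first term gives $-\frac12\int(\pa_\rho f)|\pa_\rho w|^2$, and the second is $O(\cN^2)$. The third gives the non-negative boundary term $\frac12\int_S|\nabla_yw|^2$, plus $O(\cN\|u\|_{H^s})$. Since $\pa_\rho f=2\kappa+O(\rho)$, we obtain
\[
  \bigl((2s-3)\kappa-\sup|a|\bigr)\|\pa_\rho^su\|^2\lesssim\bigl(\|Pu\|_{H^{s-1}}+\cN+\|u\|_{H^{s-1}}\bigr)\|u\|_{H^s}.
\]
Choose $s_0\geq2$ so that the constant on the left is positive for all $k\leq 1$. Together with~\eqref{EqTan} and Young's inequality, this gives $\|u\|_{H^s}\lesssim\|Pu\|_{H^{s-1}}+\|u\|_{H^{s-1}}$.

\pfstep{Estimate near infinity.} Let $u$ be supported in $r>R_1\gg1$, and put $F=(-\Delta+k^2\zeta)u$. Integration by parts and Hardy's inequality give
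\[
  \alpha(n-2-\alpha)\|u\|_{0,\alpha}^2\leq\Re\int F\bar u\,r^{2\alpha+2-n}\,dx\leq\|F\|_{0,\alpha+2}\|u\|_{0,\alpha}.
\]
The Fourier transform shows that, uniformly for $\Re\nu\geq0$,
\[
  \|w\|_{H^{s+1}}+|\nu|\|w\|_{H^{s-1}}\lesssim\|(-\Delta+\nu)w\|_{H^{s-1}}+\|w\|_{L^2}.
\]
Apply this on rescaled dyadic annuli, sum, and absorb the commutators by interpolation. The result is
\[
  \|u\|_{s+1,\alpha}+k^2\|u\|_{s-1,\alpha+2}\lesssim\|F\|_{s-1,\alpha+2}.
\]
The norm of $Pu-F$ in $H^{s-1,\alpha+2}$ is at most $C(R_1^{-1}+k)$ times the left hand side. For large $R_1$ and small $k$, we may therefore replace $F$ by $Pu$.

We combine these two estimates with interior elliptic estimates, which also control the commutators with the cutoffs. Interpolation then gives~\eqref{EqEst}. In particular, $P$ has closed range and finite-dimensional kernel.

\pfstep{Asymptotics.} Suppose $u\in H^{0,\alpha}$ solves $Pu=0$ for large $r$. If $k=0$, scaled elliptic estimates give $\chi u\in H^{\infty,\alpha}$, so $\Delta(\chi u)\in H^{\infty,\alpha+3}$. Iterating (L1) gives $\chi u\in\cA^{n-2-}$, and (L2) gives the expansion in (3). If $k>0$, then $\chi u\in\langle x\rangle^mH^\infty(\R^n)$ for some $m$. These spaces are preserved by $(-\Delta+k^2\zeta)^{-1}$, while $P+\Delta-k^2\zeta$ has coefficients in $\cA^1$. So $m$ can be lowered indefinitely, and $\chi u$ is Schwartz.

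\pfstep{The index.} Choose an invariant density, fiber metric and metric connection on $X$ which are Euclidean on the end and as above near $S$. The family
\[
  P^\flat(k)=\nabla^*p\,\nabla+r^{-3}+k^2
\]
is of wave type, and so are its convex combinations with $P(k)$. We increase $s_0$ so that~\eqref{EqEst} holds for all of them. The index is constant along a path of semi-Fredholm operators, so it suffices to show that $P^\flat(k)$ is invertible.

Injectivity follows by integration by parts, which the asymptotics justify. For $F\in\CIc(X)$, the Lax--Milgram lemma gives a weak solution of $P^\flat(k)u=F$, and $u\in H^{0,(n-2)/2}$ by Hardy's inequality. Near $S$, set $\rho=|\mathsf x|^2$ with $\mathsf x\in\R^2$. Then $4\rho|\pa_\rho u|^2=|\pa_{\mathsf x}u|^2$ and $2\rho\pa_\rho u=\mathsf x\cdot\pa_{\mathsf x}u$. Hence $u$ lifts to a rotation invariant weak solution of an elliptic equation with smooth coefficients near $\{0\}\times S\subset\R^2\times S$. The lift is smooth, so $u$ is smooth in $(\rho,y)$. By the asymptotics, $u\in\cX_k^{s,\alpha}$. The range of $P^\flat(k)$ is thus dense as well as closed. This proves (1).

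\pfstep{Regularity.} Passing from $(s,\alpha)$ to $(s',\alpha')$ can only shrink the kernel of $P_0$. It can only enlarge the annihilator of the range, since the new target space is dense in the old one. Both indices are $0$, so neither space changes. This proves (2), and (3) for $k=0$. For $k>0$, cut off $u\in\ker P(k)$ to a collar of $S$, and apply (2) to the operator $P_0+\chi_1(kP_1+k^2P_2)$, where $\chi_1\in\CIc(X)$ equals $1$ on the collar.
\end{proof}

We fix a large $s$ for the rest of the paper. Suppose $P_c(k)$ is of wave type and polynomial in $c\in\mathbb D$, with $P_0$ independent of $c$. Put
\begin{equation}\label{EqKC}
  \cK=\ker P_0,\qquad \cC=H^{s-1,5/2}/P_0\cX_0^{s,1/2},
\end{equation}
and let $\Pi\colon H^{s-1,5/2}\to\cC$ be the quotient map. The space $\cK$ does not depend on $\alpha\in(0,n-2)$, and $\dim\cK=\dim\cC$. The next lemma is a standard Grushin reduction, cf.\ \cite{SZ}.

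\begin{lemma}\label{LemmaGrushin}
For small $k>0$ and $c\in\mathbb D$, there are uniformly bounded linear maps $\mathcal U(c,k)\colon\cK\to\cX_k^{s,3/4}$, holomorphic in $c$, with the following properties.
\begin{enumerate}
\item If $k_j\to0$ and $c_j\in\mathbb D$, then $\mathcal U(c_j,k_j)h\to h$ weakly in $\cX_0^{s,3/4}$.
\item If $\mathcal E(c,k):=\Pi P_c(k)\,\mathcal U(c,k)\colon\cK\to\cC$ is not invertible, then $\ker P_c(k)\neq0$.
\end{enumerate}
If $\cK=0$, then $P_c(k)$ is invertible on $\cX_k^{s,3/4}$ for all $c\in\mathbb D$ and small $k$.
\end{lemma}
\begin{proof}
Choose $R_-\colon\cC\to\CIc(X)$ with $\Pi R_-=I$. Choose a projection $R_+$ onto $\cK$ which is given by pairings with test sections. The operator
\[
  \cX_k^{s,3/4}\oplus\cC\ni(u,e)\mapsto\bigl(P_c(k)u-R_-e,\ R_+u\bigr)\in H^{s-1,11/4}\oplus\cK
\]
has index $0$. We claim that it has a uniformly bounded inverse for small $k$. Otherwise there are $k_j\to0$, $c_j\in\mathbb D$, and unit vectors $(u_j,e_j)$ whose images tend to $0$. A subsequence converges weakly in $\cX_0^{s,3/4}\oplus\cC$. By~\eqref{EqEst} and Rellich's theorem, its limit $(u,e)$ is non-zero. It satisfies $P_0u=R_-e$ and $R_+u=0$. Applying $\Pi$ gives $e=0$, so $u\in\cK$ and then $u=0$. This is a contradiction.

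The claim contains the last statement of the lemma. In general, let $(\mathcal Uh,e)$ be the preimage of $(0,h)$. Then $e=\mathcal Eh$ and $R_+\mathcal Uh=h$, which gives (2). The same limiting argument gives (1).
\end{proof}

We also need to solve equations with slowly decaying right hand sides. Let $\Delta^{-1}\colon H^{s-1,3/2}(\R^n)\to H^{s+1,-1/2}(\R^n)$ be the right inverse given by (L1), normalized to have mean zero on the unit ball. Put $\Lambda F=-\chi\Delta^{-1}(\chi F)$. For every family of wave type and every $s\geq1$, the maps
\begin{equation}\label{EqParam}
  \Lambda\colon H^{s-1,3/2}\to H^{s+1,-1/2},\qquad I-P_0\Lambda\colon H^{s-1,3/2}\to H^{s-1,5/2}
\end{equation}
are bounded. By (L1), we moreover have
\begin{equation}\label{EqParam2}
  F\in H^{s-1,5/2}\quad\Longrightarrow\quad\Lambda F\in\chi\sfC+H^{s+1,1/2}\ \text{ for an invariant constant tensor $\sfC$.}
\end{equation}

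%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The gauge-fixed Einstein operator and constraint damping}\label{SCD}

Let $\delta=-\dv$, $\delta^*\omega=\frac12\cL_{\omega^\sharp}\bg$ and $\sfG h=h-\frac12\bg\tr h$. Since $\bg$ is Ricci-flat,
\[
  2D_\bg\Ric=\Box+2\sR-2\delta^*\delta\sfG,\qquad 2\delta\sfG\delta^*=\Box,\qquad \delta\sfG\,D_\bg\Ric=0,\qquad D_\bg\Ric\,\delta^*=0,
\]
where $\sR$ is a contraction with the Riemann tensor. We first describe the gauge potentials of decaying tensors. Let $\mathfrak k=\operatorname{span}\{T,Z,\Phi_1,\dots,\Phi_N\}$.

\begin{lemma}\label{LemmaKill}
Let $V$ be a smooth invariant vector field, and let $h=\cL_V\bg$.
\begin{enumerate}
\item If $h=0$ and $V\in\cA^\eps$ with $\eps>0$, then $V=0$.
\item If $h\in\cA^1$, and $\delta\sfG h=0$ for large $r$, then $V\in\mathfrak k+\cA^{1-}$.
\end{enumerate}
In particular, $\mathfrak k$ is the space of all invariant Killing vector fields.
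\end{lemma}
\begin{proof}
On the end, \eqref{EqProl} takes the form
\[
  \pa_x^2V=\cA^2\,\pa_xV+\cA^3\,V+\cA^0\,\pa_xh+\cA^2\,h.
\]
In case (1), let $m=\sup_{r\geq R}(|V|+r|\pa_xV|)$. Integrating twice from infinity gives $m\leq CR^{-1}m$. So $V$ vanishes for large $r$, and hence everywhere.

In case (2), Gr\"onwall's inequality along rays shows that $\pa_xV$ is bounded. Differentiating the equation then gives $\pa_x^2V\in\cA^2$. Thus $V=V_1+\cA^{0-}$, where $V_1$ is linear in $x$. Since $h$ decays, $V_1$ is a Killing field of Minkowski space. It is invariant, so $V_1\in\operatorname{span}\{\Phi_j\}$ by~\eqref{EqGroup}. After subtracting it, we have $V\in\cA^{0-}$, and $\Box V^\flat=\delta\sfG h=0$ for large $r$. Hence $\Delta(\chi V^\flat)\in\cA^{3-}$, and by (L1), $V$ is constant modulo $\cA^{1-}$. By~\eqref{EqGroup}, the constant is a combination of $T$ and $Z$.
\end{proof}

Let $E_1$ be a smoothing term from 1-forms to symmetric 2-tensors, and let $E_2$ be one in the opposite direction. They act on $\cG$-invariant tensors on $\bM$ separately for each $(t,z)$. Define
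\[
  \Ups=\delta\sfG+E_2,\qquad L=2\bigl(D_\bg\Ric+(\delta^*+E_1)\Ups\bigr),\qquad
  \cP=2\delta\sfG(\delta^*+E_1),\qquad \cQ=2\Ups\delta^*.
\]
Here $E_1$ implements constraint damping, while $E_2$ modifies the gauge condition, as suggested at the end of \cite[\S10]{HHV}. The Bianchi identity gives
\begin{equation}\label{EqBianchi}
  \delta\sfG L=\cP\Ups.
\end{equation}
The families $\widehat L(ck,k)$, $\widehat\cP(ck,k)$ and $\widehat\cQ(ck,k)$ are of wave type. Since we only study modes, there is no harm in $E_1$ and $E_2$ being non-local in space. This lets us choose them without knowing the zero modes of $\Box$.

\begin{prop}\label{PropCD}
There are real smoothing terms $E_1,E_2$ such that $\widehat\cP(0)$ and $\widehat\cQ(0)$ are invertible maps $\cX_0^{s,1/2}\to H^{s-1,5/2}$, and such that every 1-form in the range of $E_2$ is analytic near $\cH$.
\end{prop}
\begin{proof}
Let $\omega_1,\dots,\omega_m$ be a real basis of the kernel of $\widehat\Box(0)$ on 1-forms. Its range has codimension $m$. Suppose that $\eta_1,\dots,\eta_m$ span a complement of the range, and that the functionals $\ell_j$ satisfy $\ell_j(\omega_i)=\delta_{ij}$. Then $\widehat\Box(0)+\sum\ell_j(\cdot)\eta_j$ is injective, hence invertible. The $\eta_j$ can be taken from any dense subspace of $H^{s-1,5/2}$. We bring both operators into this form.

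\pfstep{Choice of $E_2$.} By Lemma~\ref{LemmaKill}(1), the tensors $\delta^*\omega_i$ are linearly independent. We can therefore take $\ell_j=\langle\delta^*(\cdot),e'_j\rangle$ with $e_j'\in\CIc(X\setminus S)$. The sections in $\CIc(X)$ which are analytic near $S$ are dense: on a collar, one approximates by finite sums of products of polynomials in $\rho$ with eigensections of the Laplacian of $S$, and averages over $\cG$. Choose the $\eta_j$ among these sections, and put $2E_2=\sum\langle\cdot,e'_j\rangle\eta_j$.

\pfstep{Choice of $E_1$.} It suffices to show that the 1-forms $\delta\sfG e$, $e\in\CIc(X)$, are dense. For then we can take $\eta_j=\delta\sfG e_j$ and $2E_1=\sum\ell_j(\cdot)e_j$. Consider a continuous functional which annihilates all of them. By averaging over $\cG$ and restricting to $X$, it defines an invariant distributional 1-form $\omega^*$ on the extension of $X$ to $\rho>-\eps$, which vanishes in $\rho<0$. Since $\sfG$ is invertible, $\delta^*\omega^*=0$. The symbol of $\delta^*$ is injective, so $\omega^*$ is a smooth Killing 1-form. It vanishes on an open set, and hence identically.
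\end{proof}

We fix these $E_1,E_2$, and increase $s$ if necessary.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Zero energy modes}\label{SZ}

Write
\[
  \widehat L(ck,k)=L_0+k(cL_t+iL_z)+k^2L_2(c).
\]
Here $L_t$ and $L_z$ are the actions of $[L,t]$ and $[L,z]$ on invariant tensors. For large $r$ they lie in $r^{-2}\Diffb^1$, while $L_2(c)\in\cA^0$. From now on, $\cK$, $\cC$ and $\Pi$ are defined by~\eqref{EqKC} with $P_0=L_0$, and
\[
  Q_t=\Pi L_t|_\cK,\qquad Q_z=\Pi L_z|_\cK.
\]

\subsection{The effective stress tensor}

By Proposition~\ref{PropF}(3), each $h\in\cK$ determines a constant symmetric tensor $\sfT(h)$ by
\[
  \sfG h\in r^{2-n}\,\sfT(h)+\cA^{n-1-}.
\]
We raise its indices with the Minkowski metric.

\begin{lemma}\label{LemmaEOS}
Every $h\in\cK$ satisfies $\Ups h=0$, $D_\bg\Ric(h)=0$, and $\sfT^{zz}(h)=-c_0^2\,\sfT^{tt}(h)$.
\end{lemma}
\begin{proof}
By~\eqref{EqBianchi}, $\Ups h\in\cA^{n-1}$ lies in $\ker\widehat\cP(0)=0$. This gives the first two claims. For large $r$, we thus have $\dv\sfG h=0$. The leading term of this equation is $(2-n)r^{-n}x_j\sfT^{ja}=0$. So all components of $\sfT$ with an $x$-index vanish.

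Since $Z$ is parallel, the $zz$-component of~\eqref{EqLin} reads $\Box\phi=0$, where $\phi=h(Z,Z)\in\cA^{n-2}$. Integrate $\dv(\bar\phi\nabla\phi)=\bg^{-1}(d\phi,d\bar\phi)$ over $X$. The flux at infinity vanishes, and so does the flux $\bar\phi\,K\phi$ through $\cH$. By (A3), the right hand side is positive wherever $d\phi\neq0$ in $X\setminus S$. Hence $\phi=0$. In dimension $n+2$ we have $h=\sfG h-\frac1n\bg\tr\sfG h$, and therefore $0=\sfT^{zz}-\frac1n(\sfT^{zz}-\sfT^{tt})$.
\end{proof}

The next lemma is where constraint damping is essential. The 1-form $\Ups u$ in its proof decays only like $r^{2-n}$, which is the decay rate of the zero modes of $\Box$.

\begin{lemma}\label{LemmaLinear}
Let $h_1,h_2\in\cK$ satisfy $Q_th_1+Q_zh_2=0$. Then there is an invariant $\breve h\in\cA^{n-2-}$ such that $u=th_1+zh_2+\breve h$ solves~\eqref{EqLin}. Moreover,
\begin{equation}\label{EqCons}
  \sfT^{t\mu}(h_1)+\sfT^{z\mu}(h_2)=0,\qquad\mu=t,z.
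\end{equation}
\end{lemma}
\begin{proof}
By assumption, we can solve $L_0\breve h=-L_th_1-L_zh_2\in\cA^n$. Proposition~\ref{PropF}(2) gives $\breve h\in\cA^{n-2-}$, and we have $Lu=0$. Since $\Ups h_j=0$, the 1-form
\[
  \Ups u=[\Ups,t]h_1+[\Ups,z]h_2+\Ups\breve h\in\cA^{n-2}
\]
is invariant. By~\eqref{EqBianchi} it lies in $\ker\widehat\cP(0)=0$, so $u$ solves~\eqref{EqLin}. Finally, $[\Ups,t]h_1=-(\sfG h_1)(\nabla t,\cdot)$, the same holds for $z$, and $\Ups\breve h\in\cA^{n-1-}$. Thus the $r^{2-n}$ term of the equation $\Ups u=0$ is~\eqref{EqCons}.
\end{proof}

\subsection{Zero modes from linear changes of coordinates}

\begin{lemma}\label{LemmaModes}
\leavevmode
\begin{enumerate}
\item There is a real $h_{\rm boost}\in\cK$ with $\sfT^{tz}(h_{\rm boost})\neq0$.
\item For every invariant constant symmetric tensor $\sfC$, there is $h_\sfC\in\chi\sfC+H^{\infty,1/2}$ with $L_0h_\sfC=0$.
\end{enumerate}
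\end{lemma}
\begin{proof}
Suppose $h\in\chi\sfC+\cA^1$ is an invariant solution of~\eqref{EqLin}. Then $\Ups h\in\cA^2\subset H^{\infty,3/2}$. By~\eqref{EqParam} and Propositions~\ref{PropCD} and~\ref{PropF}(2), we can solve $\widehat\cQ(0)\omega=-2\Ups h$ with $\omega\in H^{\infty,-1/2}$. The tensor $h+\delta^*\omega\in\chi\sfC+H^{\infty,1/2}$ is then annihilated by $\Ups$, hence by $L_0$.

For (1), apply this with $\sfC=0$ to
\[
  h=\cL_{tZ+zT}\,\bg=2\,dz\otimes_s(dt+T^\flat)\in\cA^{n-2}.
\]
For invariant $\omega$, we have $2(\delta^*\omega)(T,Z)=\omega^\sharp(\bg(T,Z))=0$. So the resulting element of $\cK$ has $tz$-component $1+g(T,T)$, and the claim follows from (A1).

For (2), note that $\sfC$ has no $tx$- or $zx$-components, by~\eqref{EqGroup}. Let
\[
  V=\sum_{\mu,\nu\in\{t,z\}}\sfC^\mu{}_\nu\,x^\nu\pa_\mu+\chi\sum_{i,j}\sfC_{ij}\,x^j\pa_{x^i},\qquad x^t=t,\quad x^z=z.
\]
Since $T$ and $Z$ are Killing fields, $h=\frac12\cL_V\bg$ is invariant and lies in $\chi\sfC+\cA^1$. We apply the first paragraph to it.
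\end{proof}

Part (2) shows that the cokernel decays faster than one would expect a priori. This is needed for $n=3$.

\begin{lemma}\label{LemmaCoker}
We have $|\Pi F|\leq C\|F\|_{s-1,3/2}$ for all $F\in H^{s-1,5/2}$.
\end{lemma}
\begin{proof}
By~\eqref{EqParam2}, $\Lambda F-h_\sfC\in H^{s+1,1/2}$ for a suitable $\sfC$. Hence $\Pi L_0\Lambda F=\Pi L_0(\Lambda F-h_\sfC)=0$. So $\Pi F=\Pi(I-L_0\Lambda)F$, and we conclude by~\eqref{EqParam}.
\end{proof}

\subsection{The unstable root}

\begin{prop}\label{PropRoot}
The map $c_0Q_t+iQ_z\colon\cK\to\cC$ is not invertible.
\end{prop}
\begin{proof}
Otherwise there is $h\in\cK$ with $(c_0Q_t+iQ_z)h=Q_th_{\rm boost}$. Apply Lemma~\ref{LemmaLinear} with $h_1=c_0h-h_{\rm boost}$ and $h_2=ih$. Writing $\sfT=\sfT(h)$ and $\sfT'=\sfT(h_{\rm boost})$, we get
\[
  c_0\sfT^{tt}+i\sfT^{tz}=\sfT'^{\,tt},\qquad c_0\sfT^{tz}+i\sfT^{zz}=\sfT'^{\,tz}.
\]
Hence $c_0\sfT'^{\,tt}-i\sfT'^{\,tz}=c_0^2\sfT^{tt}+\sfT^{zz}$, which vanishes by Lemma~\ref{LemmaEOS}. This is impossible, since $\sfT'$ is real and $\sfT'^{\,tz}\neq0$.
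\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Generalized stationary modes: absence of linear growth}\label{SN}

The goal of this section is the following result.

\begin{thm}\label{ThmND}
The map $Q_t\colon\cK\to\cC$ is invertible.
\end{thm}

All tensors in this section are real, $\cG$-invariant and independent of $z$. Integrals over cross sections of $\cH$ are taken per unit length in $z$. A solution $u$ of~\eqref{EqLin} is \emph{affine} if $u=tu_1+u_0$ with invariant $u_0,u_1$. Near $\cH$, we may replace $t$ by $v$ in this definition.

\subsection{Perturbations of the horizon}

Consider any metric of the form~\eqref{EqGN}, now allowing $f,U,\gamma$ to depend on $v$. The hypersurface $\rho=0$ is null, with generator $\ell=\nabla\rho=\pa_v-U$. Its surface gravity, rotation 1-form, second fundamental form and expansion are
\[
  \kappa=\tfrac12\pa_\rho f,\qquad
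  \varpi_A=\nabla^2\rho(\pa_A,\pa_\rho)=-\tfrac12\gamma_{AB}\pa_\rho U^B,\qquad
  \sigma=\tfrac12(\pa_v\gamma-\cL_U\gamma),\qquad\theta=\tr_\gamma\sigma.
\]
They satisfy the Raychaudhuri and Damour equations \cite[\S6]{GJ}
\begin{align*}
  \Ric(\ell,\ell)&=-\ell\theta+\kappa\theta-|\sigma|^2,\\
  \Ric(\ell,\pa_A)&=\bigl(\pa_v\varpi-\cL_U\varpi+\theta\varpi-d(\kappa+\theta)+\dv\sigma\bigr)_A.
\end{align*}
For $\bg$ itself, $U$ and $\sigma$ vanish on $\cH$.

A tensor $u$ is tangent to this class of metrics at $\bg$ if and only if $u(\pa_\rho,\cdot)=0$ near $\cH$ and $u(K,K)=0$ on $\cH$. We then say that $u$ is in \emph{null gauge}. Its \emph{horizon data} are the first variations $(\dot\gamma,\dot U,\dot\kappa,\dot\varpi)$ at $\rho=0$.

Every affine solution can be put into null gauge by adding $\cL_V\bg$, where $V$ is affine in $v$ and supported near $\cH$. Indeed,
\begin{equation}\label{EqGaugeChange}
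  (\cL_V\bg)_{vv}|_{\rho=0}=2(\pa_v-\kappa)V^\rho,\qquad(\cL_V\bg)_{\rho a}=\bg_{ab}\pa_\rho V^b+\pa_aV^v.
\end{equation}
Since $\pa_v-\kappa$ is invertible on affine functions of $v$, the first equation determines $V^\rho$ on $\cH$. The second determines $\pa_\rho V^v$, and then $\pa_\rho V$. The values of $V^v$ and $V^A$ on $\cH$ remain free. We will use two residual gauge changes.
\begin{enumerate}
\item[(G1)] For an invariant vector field $W$ on $S\times\R_z$, the choice $V=vW$ adds $W$ to $\dot U$.
\item[(G2)] For an invariant function $\varphi$ on $S$, the invariant $V$ with $V|_\cH=\varphi\,\pa_v$ adds $\kappa\,d\varphi$ to $\dot\varpi$ and leaves the other data unchanged.
\end{enumerate}
To verify (G2), note that~\eqref{EqGaugeChange} gives $V^v=\varphi$, $V^A=O(\rho)$ and $V^\rho=O(\rho^2)$. Hence $(\cL_V\bg)_{vA}=-2\kappa\rho\,\pa_A\varphi+O(\rho^2)$, $(\cL_V\bg)_{vv}=O(\rho^2)$ and $(\cL_V\bg)_{AB}=O(\rho)$.

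For an affine solution in null gauge, the linearized Raychaudhuri equation reads $(\pa_v-\kappa)\dot\theta=0$. As $\dot\theta$ is affine in $v$, it vanishes. Thus
\begin{equation}\label{EqDamour}
  \dot\sigma=\tfrac12(\pa_v\dot\gamma-\cL_{\dot U}\gamma),\qquad\tr\dot\sigma=0,\qquad
  \pa_v\dot\varpi-\cL_{\dot U}\varpi=d\dot\kappa-\dv\dot\sigma.
\end{equation}

\subsection{Unique continuation}

\begin{lemma}\label{LemmaFlat}
Let $h$ be an invariant solution of~\eqref{EqLin} near $\cH$, in null gauge and with vanishing horizon data. Then $h=O(\rho^\infty)$.
\end{lemma}
\begin{proof}
We show by induction that $h_{AB}=O(\rho^j)$ and $h_{vv},h_{vA}=O(\rho^{j+1})$. For $j=1$ this is the hypothesis. Assume it for some $j\geq1$, and linearize
\[
  \Ric_{AB}=\pa_c\Gamma^c_{AB}-\pa_A\Gamma^c_{cB}+\Gamma^c_{cd}\Gamma^d_{AB}-\Gamma^c_{Ad}\Gamma^d_{Bc}.
\]
The variations of all Christoffel symbols are $O(\rho^j)$, except for those of $\Gamma^v_{AB}$ and $\Gamma^A_{\rho B}$, which are $O(\rho^{j-1})$. The latter occur only multiplied by $\Gamma^c_{cv}$, $\Gamma^A_{vB}$ or $\Gamma^\rho_{AB}$, and these vanish on $\cH$. Since $2\Gamma^\rho_{AB}=(\cL_U\gamma-f\pa_\rho\gamma)_{AB}$, we obtain
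\[
  0=D_\bg\Ric(h)_{AB}=-\kappa\,\pa_\rho(\rho\pa_\rho h_{AB})+O(\rho^j).
\]
Hence $h=O(\rho^{j+1})$. Modulo $O(\rho^j)$, only second $\rho$-derivatives now contribute to $D_\bg\Ric(h)$. For $a=v,A$ this gives
\[
  0=2D_\bg\Ric(h)_{\rho a}=\pa_\rho^2h_{va}+O(\rho^j),
\]
so $h_{va}=O(\rho^{j+2})$.
\end{proof}

We use the following special case of \cite[Theorem~1.7]{PV}, which builds on \cite{GZ}. Consider an analytic spacetime with an analytic null hypersurface generated by an analytic Killing field $K$ of nowhere vanishing surface gravity. Let $h$ be a smooth tensor on a two-sided neighborhood of the hypersurface. If $\cL_Kh=0$ and $(\Box+2\sR)h$ is analytic, then $h$ is analytic near the hypersurface.

\begin{prop}\label{PropUC}
Let $h$ be an invariant solution of~\eqref{EqLin} on $\bM$ such that $\delta\sfG h$ is analytic near $\cH$. Suppose that $h-\cL_V\bg=O(\rho^\infty)$ for an invariant vector field $V$ defined near $\cH$. Then $h=\cL_{V'}\bg$ on $\bM$ for an invariant vector field $V'$ with $V'=V$ on $\cH$.
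\end{prop}
\begin{proof}
\pfstep{Analyticity at the horizon.} We have $(\Box+2\sR)h=2\delta^*\delta\sfG h$, and the right hand side extends analytically across $\cH$. We first extend $h$ as a solution. Any smooth invariant extension solves the equation up to an error $F$ which vanishes for $\rho\geq0$. In $\rho<0$, put $\rho=-\tau^2$. By~\eqref{EqSymb}, the operator $\Box+2\sR$ on invariant tensors becomes a wave operator in $(\tau,y)$, with coefficients smooth down to $\tau=0$, plus a term $\tau^{-1}a\,\pa_\tau$ with smooth $a$. Solve $(\Box+2\sR)w=F$ with zero data at $\tau=\tau_0>0$. The $H^m$ energy estimate bounds $w(\tau)$, for $\tau\geq\tau_0$, by
\[
  C_m\int_0^\tau(\tau/\tau')^{C_m}\|F(\tau')\|_{H^m(S)}\,d\tau'=O(\tau^\infty),
\]
uniformly in $\tau_0$. Letting $\tau_0\to0$ along a subsequence, we get a solution $w$ which vanishes to infinite order at $\rho=0$. Subtracting it gives the desired extension. By the theorem quoted above, $h$ is analytic near $\cH$.

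\pfstep{Analyticity in the exterior, up to gauge.} Near a point outside $\cH$, choose a timelike $W\in\mathfrak k$. On $W$-invariant tensors, $\Box$ reduces to an elliptic operator with analytic coefficients. We can thus locally solve $\Box\omega=-2\delta\sfG h$ with $\cL_W\omega=0$. The tensor $h+\delta^*\omega$ is then $W$-invariant and annihilated by $\Box+2\sR$, so it is analytic.

\pfstep{Continuation of the gauge potential.} We follow Nomizu's argument for Killing fields \cite{Nom}. Let $h'$ be analytic on a convex coordinate patch, and suppose that $h'-\cL_V\bg$ vanishes to infinite order at a point $q$ of the patch. Solve the ODE~\eqref{EqProl}, with $h'$ in place of $\cL_V\bg$, along the rays from $q$, starting from the 1-jet of $V$. This gives an analytic vector field $V'$ with the same Taylor series at $q$ as $V$. The analytic tensor $h'-\cL_{V'}\bg$ vanishes to infinite order at $q$, and hence on the whole patch.

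By the first two steps, $\bM$ is therefore covered by patches on which every germ of a solution of $\cL_{V'}\bg=h$ extends uniquely. Such a germ, with the 1-jet of $V$, exists at a point of $\cH$. Since $\bM$ is simply connected, it extends to a global solution $V'$. The 1-jets of $V$ and $V'$ solve the same ODE along curves in the connected set $\cH$, so they agree there. Finally, the pushforward of $V'$ by a symmetry differs from $V'$ by a Killing field whose 1-jet vanishes on $\cH$. So $V'$ is invariant.
\end{proof}

The following lemma is a linearized form of Hawking's rigidity theorem.

\begin{lemma}\label{LemmaRigid}
For an invariant solution of~\eqref{EqLin} in null gauge, $\dot\sigma=0$, the function $\dot\kappa$ is constant, and $\dot U\in\operatorname{span}\{Z,\Phi_1,\dots,\Phi_N\}$.
\end{lemma}
\begin{proof}
By~\eqref{EqDamour}, we have $\dot\sigma=-\frac12\cL_{\dot U}\gamma$, $\dv\dot U=0$, and $\dv\dot\sigma=d\dot\kappa+\cL_{\dot U}\varpi$. Evaluate the last equation on $\dot U$ and integrate:
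\[
  \int|\dot\sigma|^2\,d\gamma=\int\dot U\bigl(\dot\kappa+\varpi(\dot U)\bigr)\,d\gamma=0.
\]
So $\dot U$ is a Killing field of $\gamma$. Taking the divergence of $d\dot\kappa=-\cL_{\dot U}\varpi$ and using~\eqref{EqDivFree}, we find that $\dot\kappa$ is harmonic. It is thus constant, and $\cL_{\dot U}\varpi=0$.

Extend $\dot U$ to be independent of $v$ and $\rho$. Then $\cL_{\dot U}\bg$ is an invariant solution in null gauge, with horizon data $(\cL_{\dot U}\gamma,0,0,\cL_{\dot U}\varpi)=0$. By Lemma~\ref{LemmaFlat} and Proposition~\ref{PropUC} with $h=0$, the field $\dot U$ is the restriction to $\cH$ of an invariant Killing field. This lies in $\mathfrak k$ by Lemma~\ref{LemmaKill}. It has no $T$-component because $\dot Uv=0$.
\end{proof}

\subsection{The flux identity}

For affine solutions $u_1,u_2$ in null gauge, whose data we mark by subscripts, define
\[
  \beta(u_1,u_2)=\int_{\rho=v=0}\Bigl((\tr\dot\gamma_1)\bigl(\dot\kappa_2+\varpi(\dot U_2)\bigr)+2\dot\varpi_1(\dot U_2)+\langle\dot\sigma_1,\dot\gamma_2\rangle\Bigr)\,d\gamma.
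\]
The antisymmetric part of $\beta$ is the known symplectic flux through a null hypersurface, see for example \cite{HF}. We include the short derivation.

\begin{lemma}\label{LemmaFlux}
Let $h\in r^{2-n}\sfC+\cA^{n-1-}$, with $\sfC$ constant, and $h_0\in\cA^{n-2-}$ be invariant. Let $u=h_0$ or $u=th+h_0$. If $h$ and $u$ solve~\eqref{EqLin} and are in null gauge, then $\beta(u,h)=\beta(h,u)$.
\end{lemma}
\begin{proof}
For a variation of an arbitrary metric $\mathsf g$, denoted by a dot, put
\[
  \Theta^c=|\det\mathsf g|^{1/2}\bigl(\mathsf g^{ab}\dot\Gamma^c_{ab}-\mathsf g^{cb}\dot\Gamma^a_{ab}\bigr).
\]
The Palatini identity states that $\pa_c\Theta^c=|\det\mathsf g|^{1/2}\mathsf g^{ab}\dot{\Ric}_{ab}$. Vary a second time and antisymmetrize. This gives a vector density $w(u_1,u_2)$, antisymmetric and of the form $u_1*\nabla u_2-u_2*\nabla u_1$, which is divergence free when $u_1,u_2$ solve~\eqref{EqLin}.

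Since $w(h,h)=0$, the current $w(u,h)$ is invariant. It equals $w(h_0,h)\in\cA^{2n-3-}$, plus a term $h*h*dt\in\cA^{2n-4}$ in the second case. For $n\geq4$, its flux through large spheres thus tends to $0$. The same holds for $n=3$, because the leading part of $h*h*dt$ is then $r^{-2}$ times a constant vector, which has zero flux through spheres. By the divergence theorem on $X$, we get $\int_Sw^\rho(u,h)=0$.

Now consider variations within the class~\eqref{EqGN}. There $|\det\mathsf g|=\det\gamma$, $\Gamma^\rho_{ab}=-\nabla_a\nabla_b\rho$, and
\[
  \mathsf g^{-1}=2\,\pa_\rho\otimes_s(\pa_v-U)+f\pa_\rho^2+\gamma^{-1}.
\]
At $\rho=0$, we have $\mathsf g^{ab}\Gamma^\rho_{ab}=-\theta-2\kappa$ and $\nabla_A\nabla_B\rho=\sigma_{AB}$. It follows that
\[
  \mathsf g^{ab}\dot\Gamma^\rho_{ab}=-\dot\theta-2\dot\kappa-2\varpi(\dot U)-\langle\sigma,\dot\gamma\rangle,\qquad
  \mathsf g^{\rho b}\dot\Gamma^a_{ab}=\tfrac12\ell(\tr\dot\gamma)=\dot\theta+\dv\dot U.
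\]
Therefore
\[
  \int_S\Theta^\rho=-\int\bigl(2\dot\theta+2\dot\kappa+2\varpi(\dot U)+\langle\sigma,\dot\gamma\rangle\bigr)\,d\gamma.
\]
Vary this at $\bg$, where $\sigma=0$, antisymmetrize, and use $\dot\theta_1=\dot\theta_2=0$. The result is $\int_Sw^\rho(u_1,u_2)=\beta(u_2,u_1)-\beta(u_1,u_2)$.
\end{proof}

For a metric of the form~\eqref{EqGN} and $W\in\operatorname{span}\{Z,\Phi_j\}$, put $A=\int d\gamma$ and $J_W=\int\varpi(W)\,d\gamma$.

\begin{lemma}\label{LemmaFamily}
As $h'\in\cA^{n-2}$ ranges over the invariant solutions of~\eqref{EqLin} in null gauge, the vector $(\dot A,\dot J_{\Phi_1},\dots,\dot J_{\Phi_N},\dot J_Z)$ takes all values in $\R^{N+2}$.
\end{lemma}
\begin{proof}
Consider the metrics $g_b+dz^2$ from (A5), and the pullbacks $\bg_\tau$ of $\bg$ by the flow of $tZ+zT$. They are invariant, and $\cH$ is null for each of them. Gaussian null coordinates based on the same coordinates $(v,y)$ on $\cH$ bring them into the form~\eqref{EqGN}. Their first variations then have the required properties.

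If $W$ is a Killing field of such a metric, then $\varpi(W)=\frac12dW^\flat(\ell,\pa_\rho)$. So $J_W$ is a fixed non-zero multiple of the Komar integral of $W$. By (A5), the first family realizes all values of $(\dot A,\dot J_{\Phi_j})$, and it has $J_Z=0$. For the second family, $Z^\flat=dz+\tau(dt+T^\flat)+O(\tau^2)$. Thus $\dot J_Z$ is a non-zero multiple of $\int_S\star_g\,dT^\flat$. The integrand is closed, and evaluation at infinity shows that the integral is a non-zero multiple of $\mathfrak m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmND}]
It suffices to prove injectivity. Let $h_*\in\ker Q_t$. Since $L$ is real, we may take $h_*$ real. Lemma~\ref{LemmaLinear} gives a real affine solution $th_*+\breve h$. Put it into null gauge, and use (G1) to arrange $\dot U=0$ at $v=0$. Denote the result by $u$, and let $h=\cL_Tu$. Then $h$ is an invariant solution in null gauge. It differs from $h_*$ by $\cL_V\bg$, where $V$ is invariant and supported near $\cH$.

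By Lemma~\ref{LemmaRigid}, $\dot\sigma_h=0$, and $\dot U_u=v\dot U_h$ is a Killing field of $\gamma$. At $v=0$, the equations~\eqref{EqDamour} for $u$ therefore read
\begin{equation}\label{EqData}
  \dot\sigma_u=\tfrac12\dot\gamma_h,\qquad\tr\dot\gamma_h=0,\qquad\dot\varpi_h=d\dot\kappa_u-\tfrac12\dv\dot\gamma_h.
\end{equation}

\pfstep{Vanishing of $\dot\kappa_h$ and $\dot U_h$.} Let $h'$ be as in Lemma~\ref{LemmaFamily}. By Lemma~\ref{LemmaRigid}, $\dot U_{h'}$ is a Killing field of $\gamma$, so it is orthogonal to gradients and to divergences of symmetric tensors. Hence~\eqref{EqData} gives $\beta(h,h')=0$. Using Lemmas~\ref{LemmaRigid} and~\ref{LemmaFlux}, we get
\[
  0=\beta(h',h)=2\dot\kappa_h\,\dot A(h')+2\dot J_{\dot U_h}(h').
\]
By Lemma~\ref{LemmaFamily}, this forces $\dot\kappa_h=0$ and $\dot U_h=0$.

\pfstep{Vanishing of $\dot\gamma_h$ and $\dot\varpi_h$.} Since $\dot U_u=0$ at $v=0$, we have $\beta(h,u)=0$. By Lemma~\ref{LemmaFlux},
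\[
  0=\beta(u,h)=\frac12\int|\dot\gamma_h|^2\,d\gamma.
\]
So $\dot\gamma_h=0$. By~\eqref{EqData}, $\dot\varpi_h$ is then exact, and we remove it by (G2).

\pfstep{Conclusion.} By Lemma~\ref{LemmaFlat}, we now have $h_*-\cL_V\bg=O(\rho^\infty)$ for an invariant $V$. Moreover, $\delta\sfG h_*=-E_2h_*$ is analytic near $\cH$ and vanishes for large $r$. By Proposition~\ref{PropUC} and Lemma~\ref{LemmaKill}(2), we can write $h_*=\delta^*\omega$ with an invariant $\omega\in\cA^{1-}$. Then $\widehat\cQ(0)\omega=2\Ups h_*=0$. Hence $\omega=0$ and $h_*=0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of linear instability}\label{SPf}

We can now state and prove the full version of Theorem~\ref{ThmI}.

\begin{thm}\label{ThmMain}
Let $(M,g)$ be an admissible black hole of dimension $n+1\geq4$. There is $k_0>0$ such that for every $k\in(0,k_0)$, there exist $\lambda(k)\in\C$ and a non-zero symmetric 2-tensor $\sfh=e^{\lambda(k)t}\sfh_0$ on $M$ with the following properties.
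\begin{enumerate}
\item We have $\Re\lambda(k)>0$, and $\lambda(k)/k\to(n-1)^{-1/2}$ as $k\to0$.
\item The tensor $\sfh_0$ is invariant under $T$ and $\cG$, smooth up to $\cH$, and Schwartz at infinity.
\item The tensor $\sfh$ solves the massive spin $2$ equations
\[
  (\Box_g+2\sR_g+k^2)\sfh=0,\qquad\delta_g\sfh=0,\qquad\tr_g\sfh=0.
\]
\item Let $Y$ be a Ricci-flat Riemannian manifold, and let $\psi\neq0$ solve $\Delta_Y\psi=-k^2\psi$. Then $\psi\,\sfh$ solves the linearized Einstein vacuum equation on $M\times Y$. It is not the Lie derivative of the product metric along any vector field on $(M\setminus\cH)\times Y$.
\end{enumerate}
\end{thm}

Theorem~\ref{ThmI} follows from this and Lemma~\ref{LemmaMP}, with $Y=\R$ and $\psi=e^{ikz}$. If $Y$ is closed, its first non-zero eigenvalue is less than $k_0^2$ after a sufficiently large rescaling. In particular, all sufficiently long periodic strings and all sufficiently large toroidal branes over $M$ are linearly unstable.

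\begin{proof}[Proof of Theorem~\ref{ThmMain}]
\pfstep{The effective matrix.} Apply Lemma~\ref{LemmaGrushin} to $\widehat L(ck,k)$. Let $h\in\cK$ have unit norm, and put $w=\mathcal U(c,k)h$. Then
\begin{equation}\label{EqEff}
  k^{-1}\mathcal E(c,k)h=\Pi(cL_t+iL_z)w+k\,\Pi L_2(c)w.
\end{equation}
Since $w$ is bounded in $\cX_k^{s,3/4}$, we have $\|w\|_{s-1,3/4}\lesssim1$ and $\|w\|_{s-1,11/4}\lesssim k^{-2}$. Lemma~\ref{LemmaCoker} and H\"older's inequality give
\[
  k\,|\Pi L_2(c)w|\lesssim k\,\|w\|_{s-1,3/2}\lesssim k\,\|w\|_{s-1,3/4}^{5/8}\|w\|_{s-1,11/4}^{3/8}\lesssim k^{1/4}.
\]
The maps $\Pi L_t$ and $\Pi L_z$ are bounded on $\cX_0^{s,3/4}$ and have finite rank. By Lemma~\ref{LemmaGrushin}(1), we can thus pass to the limit in~\eqref{EqEff} along any sequence $k_j\to0$, $c_j\to c$. Hence
\[
  k^{-1}\mathcal E(c,k)\to cQ_t+iQ_z\quad\text{as }k\to0,\text{ uniformly for }c\in\mathbb D.
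\]

\pfstep{Existence of a mode.} Fix bases of $\cK$ and $\cC$. By Theorem~\ref{ThmND}, the polynomial $\det(cQ_t+iQ_z)$ is not identically zero. By Proposition~\ref{PropRoot}, it vanishes at $c_0$. By Rouch\'e's theorem, $\det\mathcal E(\cdot,k)$ has a zero $c(k)$ for every small $k>0$, with $c(k)\to c_0$. Put $\lambda=\lambda(k)=c(k)k$, which satisfies (1). Lemma~\ref{LemmaGrushin}(2) and Proposition~\ref{PropF}(3) give a smooth, invariant, Schwartz tensor $u_0\neq0$ such that $u=e^{\lambda t+ikz}u_0$ solves $Lu=0$.

\pfstep{The gauge condition.} By Proposition~\ref{PropCD} and the last statement of Lemma~\ref{LemmaGrushin}, the operators $\widehat\cP(\lambda,k)$ and $\widehat\cQ(\lambda,k)$ are invertible for small $k$. Since $\cP\Ups u=0$ by~\eqref{EqBianchi}, we get $\Ups u=0$. Therefore $u$ solves~\eqref{EqLin}.

\pfstep{Reduction to $M$.} With the index $a$ referring to $M$, define a 1-form $\omega$ by
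\[
  \omega_z=\frac{u_{zz}}{ik},\qquad\omega_a=\frac{2u_{az}-\pa_a\omega_z}{ik}.
\]
It is a smooth Schwartz mode with the same frequencies as $u$. We have $u-\delta^*\omega=e^{ikz}\sfh$, where $\sfh=e^{\lambda t}\sfh_0$ is a tensor on $M$ which satisfies (2). If $\sfh$ vanished, then $\cQ\omega=2\Ups u=0$ would give $\omega=0$ and $u=0$. So $\sfh\neq0$.

The $zz$-component of the equation $D_\bg\Ric(e^{ikz}\sfh)=0$ gives $\tr_g\sfh=0$. The $az$-components then give $\delta_g\sfh=0$, and the remaining components give the wave equation in (3).

\pfstep{Proof of (4).} By (3), the tensor $\psi\sfh$ is trace free, divergence free, and annihilated by $\Box+2\sR$ on $M\times Y$. It thus solves the linearized Einstein equation. Suppose that $\psi\sfh=\delta^*(\omega_M+\omega_Y)$, where we split the 1-form according to the product. The $YY$-components show that $\omega_Y$ is a Killing form on each fiber, so $\dv_Y\omega_Y=0$. The $Y$-divergence of the mixed components then gives $\Delta_Y\omega_M=0$. Applying $\Delta_Y$ to the $MM$-components $\psi\sfh=\delta_g^*\omega_M$, we obtain $k^2\psi\sfh=0$. This is a contradiction.
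\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\begin{thebibliography}{DFMRS10}

\bibitem[AHW22]{AHW} L.~Andersson, D.~H\"afner, and B.~F. Whiting. Mode analysis for the linearized Einstein equations on the Kerr metric: the large $\mathfrak a$ case. arXiv:2207.12952.

\bibitem[BF13]{BF} E.~Babichev and A.~Fabbri. Instability of black holes in massive gravity. \emph{Class. Quantum Grav.} 30, 2013.

\bibitem[Bar86]{Bar} R.~Bartnik. The mass of an asymptotically flat manifold. \emph{Comm. Pure Appl. Math.} 39, 1986.

\bibitem[BCP13]{BCP} R.~Brito, V.~Cardoso, and P.~Pani. Massive spin-2 fields on black hole spacetimes: instability of the Schwarzschild and Kerr solutions and bounds on the graviton mass. \emph{Phys. Rev. D} 88, 2013.

\bibitem[Buc05]{Buc} A.~Buchel. A holographic perspective on Gubser--Mitra conjecture. \emph{Nucl. Phys. B} 731, 2005.

\bibitem[CEH10]{CEH} J.~Camps, R.~Emparan, and N.~Haddad. Black brane viscosity and the Gregory--Laflamme instability. \emph{JHEP} 05:042, 2010.

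\bibitem[Col21]{Col} S.~C. Collingbourne. The Gregory--Laflamme instability of the Schwarzschild black string exterior. \emph{J. Math. Phys.} 62, 2021. arXiv:2007.08441.

\bibitem[DR09]{DR} M.~Dafermos and I.~Rodnianski. The red-shift effect and radiation decay on black hole spacetimes. \emph{Comm. Pure Appl. Math.} 62, 2009.

\bibitem[DFMRS10]{DFMRS} \'O.~J.~C. Dias, P.~Figueras, R.~Monteiro, H.~S. Reall, and J.~E. Santos. An instability of higher-dimensional rotating black holes. \emph{JHEP} 05:076, 2010.

\bibitem[DIMSW22]{DIMSW} \'O.~J.~C. Dias, T.~Ishii, K.~Murata, J.~E. Santos, and B.~Way. Gregory--Laflamme encounters superradiance. arXiv:2211.02672.

\bibitem[DS26]{DS} \'O.~J.~C. Dias and J.~E. Santos. Separation of variables for massive spin-2 fields on the Kerr black hole. arXiv:2610.40780.

\bibitem[ES23]{ES} W.~E. East and N.~Siemonsen. Instability and backreaction of massive spin-2 fields around black holes. arXiv:2309.05096.

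\bibitem[EHNO10]{EHNO} R.~Emparan, T.~Harmark, V.~Niarchos, and N.~A. Obers. Essentials of blackfold dynamics. \emph{JHEP} 03:063, 2010.

\bibitem[GZ21]{GZ} J.~Galkowski and M.~Zworski. Analytic hypoellipticity of Keldysh operators. \emph{Proc. Lond. Math. Soc.} 123, 2021.

\bibitem[GJ06]{GJ} E.~Gourgoulhon and J.~L. Jaramillo. A $3+1$ perspective on null hypersurfaces and isolated horizons. \emph{Phys. Rep.} 423, 2006.

\bibitem[GL93]{GL} R.~Gregory and R.~Laflamme. Black strings and $p$-branes are unstable. \emph{Phys. Rev. Lett.} 70, 1993.

\bibitem[GM01]{GM} S.~S. Gubser and I.~Mitra. The evolution of unstable black holes in anti-de Sitter space. \emph{JHEP} 08:018, 2001.

\bibitem[GCHM05]{GCHM} C.~Gundlach, G.~Calabrese, I.~Hinder, and J.~M. Mart\'in-Garc\'ia. Constraint damping in the Z4 formulation and harmonic gauge. \emph{Class. Quantum Grav.} 22, 2005.

\bibitem[HHV21]{HHV} D.~H\"afner, P.~Hintz, and A.~Vasy. Linear stability of slowly rotating Kerr black holes. \emph{Invent. Math.} 223, 2021. arXiv:1906.00860.

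\bibitem[HHV25]{HHV2} D.~H\"afner, P.~Hintz, and A.~Vasy. Linear stability of Kerr black holes in the full subextremal range. Preprint, 2025.

\bibitem[Hin26a]{HinCD} P.~Hintz. Constraint damping on subextremal Kerr spacetimes. arXiv:2606.27658.

\bibitem[Hin26b]{HinNL} P.~Hintz. Nonlinear stability of subextremal Kerr black holes. arXiv:2606.28253.

\bibitem[HV18]{HV} P.~Hintz and A.~Vasy. The global non-linear stability of the Kerr--de Sitter family of black holes. \emph{Acta Math.} 220, 2018.

\bibitem[HW13]{HW} S.~Hollands and R.~M. Wald. Stability of black holes and black branes. \emph{Comm. Math. Phys.} 321, 2013. arXiv:1201.0463.

\bibitem[HF17]{HF} F.~Hopfm\"uller and L.~Freidel. Gravity degrees of freedom on a null surface. \emph{Phys. Rev. D} 95, 2017.

\bibitem[KP21]{KP} K.~Kr\"oncke and O.~Petersen. Non-degenerate Killing horizons in analytic vacuum spacetimes. Preprint, 2021.

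\bibitem[McO79]{McO} R.~C. McOwen. The behavior of the Laplacian on weighted Sobolev spaces. \emph{Comm. Pure Appl. Math.} 32, 1979.

\bibitem[Mon82]{Mon} V.~Moncrief. Neighborhoods of Cauchy horizons in cosmological spacetimes with one Killing field. \emph{Ann. Physics} 141, 1982.

\bibitem[MI83]{MI} V.~Moncrief and J.~Isenberg. Symmetries of cosmological Cauchy horizons. \emph{Comm. Math. Phys.} 89, 1983.

\bibitem[MP86]{MP} R.~C. Myers and M.~J. Perry. Black holes in higher dimensional space-times. \emph{Ann. Physics} 172, 1986.

\bibitem[Nom60]{Nom} K.~Nomizu. On local and global existence of Killing vector fields. \emph{Ann. of Math.} 72, 1960.

\bibitem[PV23]{PV} O.~Petersen and A.~Vasy. Analyticity of quasinormal modes in the Kerr and Kerr--de Sitter spacetimes. \emph{Comm. Math. Phys.} 402, 2023. arXiv:2104.04500.

\bibitem[PW15]{PW} K.~Prabhu and R.~M. Wald. Black hole instabilities and exponential growth. \emph{Comm. Math. Phys.} 340, 2015. arXiv:1501.02522.

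\bibitem[SZ07]{SZ} J.~Sj\"ostrand and M.~Zworski. Elementary linear algebra for advanced spectral problems. \emph{Ann. Inst. Fourier} 57, 2007.

\bibitem[Vas13]{Vas13} A.~Vasy. Microlocal analysis of asymptotically hyperbolic and Kerr--de Sitter spaces (with an appendix by S.~Dyatlov). \emph{Invent. Math.} 194, 2013.

\bibitem[Vas21]{Vas21} A.~Vasy. Resolvent near zero energy on Riemannian scattering (asymptotically conic) spaces. \emph{Pure Appl. Anal.} 3, 2021.

\bibitem[War15]{War} C.~M. Warnick. On quasinormal modes of asymptotically anti-de Sitter black holes. \emph{Comm. Math. Phys.} 333, 2015.

\end{thebibliography}

\end{document}
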